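# Serre's uniformity conjecture for elliptic curves with square discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve without complex multiplication. If the discriminant of $E$ is a square, we prove that its mod $p$ Galois representation is surjective for every prime $p\ge 11$. This bound is sharp. It follows that Serre's uniformity conjecture, with the conjectured bound 37, holds for every curve whose mod 2 representation is not surjective. We also treat infinitely many other square classes of discriminants.

## 1. Introduction

Let $\rho_{E,p}$ be the Galois representation on $E[p]$. Serre [Se72, Se81] asked whether $\rho_{E,p}$ is surjective for every non-CM curve $E/\mathbb Q$ and every prime $p>37$. Write $N(p)\subset \mathrm{GL}_2(\mathbb F_p)$ for the normaliser of a non-split Cartan subgroup.

### Previous results

* For $p>37$, a non-surjective image is conjugate into $N(p)$ (Serre [Se81], Mazur [Ma], Bilu–Parent–Rebolledo [BPR]). It is then all of $N(p)$ (Furio–Lombardo [FL]).
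* Lemos [Le] proved the bound 37 for curves with a non-trivial rational cyclic isogeny, and for curves whose image at some prime normalises a split Cartan subgroup.
* Moon-Black [MB] treats $p$ in prescribed congruence classes. For example, if the image lies in $N(p)$ and $p\equiv1\pmod 4$, then the mod 4 image is full or lies in the normaliser of a non-split Cartan subgroup.
* Turcas [Tu] deduces a uniform bound from the Bombieri–Lang conjecture. He also reports an announcement by Alpöge, without proofs, of surjectivity for $p>2^{2^{161}}$. Neither gives the bound 37, and we use neither.

Lemos shows that $j(E)$ is integral and then lists the integral values in his families. This cannot settle the square discriminant family $j=t^2+1728$, which has infinitely many integral values.

### New results

Let $D(E)$ be the squarefree integer in the square class of the discriminant of $E$. Call a squarefree integer $D$ *admissible* if it has no prime factor $\equiv3\pmod4$ and either $D<0$ or $D\equiv1\pmod 8$.

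**Theorem A.** *Let $E/\mathbb Q$ have $j(E)\ne1728$ and $D=D(E)$ admissible. If $p\geq 11$ and $p>6\sqrt{|D|}$, then the image of $\rho_{E,p}$ is not conjugate into $N(p)$.*

**Theorem B.** *Let $E/\mathbb Q$ be a non-CM elliptic curve.*

1. *If $D(E)=1$, then $\rho_{E,p}$ is surjective for all $p\ge11$. This bound is sharp.*
2. *If $\rho_{E,2}$ is not surjective, or if $D(E)\in\{-1,-2\}$, then $\rho_{E,p}$ is surjective for all $p>37$.*
3. *If $D(E)$ is admissible, then $\rho_{E,p}$ is surjective for all $p>\max(37,6\sqrt{|D(E)|})$.*

By part 2 and [DD], a counterexample to Serre's conjecture must have surjective 2-adic representation, or $D(E)=2$, or $j(E)=-4t^3(t+8)$ with $t\in\mathbb Q$. We do not settle those cases.

### Method

We start from Morrow's idea [Mo] of studying two simultaneous conditions on Galois images through a fibre product of modular curves. For square discriminant, this product is the double cover $t^2=j-1728$ of a curve of level $p$. Morrow studies it by computer for $p\le13$. He leaves $p=11$ as a conjecture and records Rouse's evidence that the Prym variety then has analytic rank 0.

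We use this double cover and its Prym variety for all $p$ at once. A counterexample must be 2-adically close to a branch point with $j=1728$ (§3). Using quaternionic forms, we construct a differential from a rank zero quotient that is non-zero modulo 4 there (§§4–6). Chabauty's method then finishes the proof (§7).

The formal immersion strategy is Mazur's [Ma], and the use of an auxiliary level to obtain rank zero quotients is due to Darmon–Merel [DM]. Gross vectors were used for rational points by Parent [Pa]; see also [Ya]. The map $c$ of §4 is a 2-adic lift of Serre's restriction of modular forms to supersingular points [Se96].

## 2. Notation and quoted theorems

Put $W=W(\overline{\mathbb F}_2)\subset\mathbb C_2$ and fix an isomorphism $\mathbb C_2\cong\mathbb C$. Let $\chi_D$ be the character of $\mathbb Q(\sqrt D)$.

Let $\bar E$ be the supersingular curve $y^2+y=x^3$ over $\overline{\mathbb F}_2$. Its endomorphism ring is the Hurwitz order $O$ in the rational Hamilton quaternions $B$, with basis $1,\mathbf i,\mathbf j,\mathbf k$. We have $\widehat B^\times=B^\times\widehat O^\times$.

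Conjugation by $O[1/2]^\times$ acts on pure quaternions as the rotation group $S_4$ of the cube. The group $O^\times$ maps onto $A_4$, and $Q_8=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ maps onto the normal four-group $V$.

A *Cartan structure* on an elliptic curve $E$ is a subfield $C\subset\operatorname{End}E[p]$ of order $p^2$. Let $\mathcal S$ be the set of Cartan structures on $\bar E$. Each has the form $[v]:=\mathbb F_p[v]$ for a pure quaternion $v\in O/p$, unique up to scaling.

Besides standard facts on modular curves, we use the following theorems.

**(F)** (Fontaine; [Ed, Thm. 2.6].) Suppose a weight 2 newform of odd level has $a_2\equiv0$ modulo a prime above 2. Then inertia at 2 acts on the residual representation by $\psi\oplus\psi^2$, where $\psi$ is a tame character of order 3.

**(JL)** (Jacquet–Langlands; for the local statement see [BH, §56].) An infinite-dimensional automorphic representation $\pi'$ of $B^\times$, trivial at infinity, corresponds to a weight 2 cuspidal representation $\pi$ of $\mathrm{GL}_2$ with the same components at odd primes. If $\pi'_2$ contains a character of $O_2^\times$ of order 3, then $\pi_2$ is supercuspidal of depth zero. It therefore contains the sign character of $\mathrm{GL}_2(\mathbb Z_2)\to \mathrm{GL}_2(\mathbb F_2)\cong S_3$.

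**(W)** (Waldspurger [Wa].) Let $\pi'$ be as in (JL), with trivial central character, and let $K'\subset B$ be a quadratic field. If some vector of $\pi'$ has non-zero toric period against $\chi_D\circ \mathrm N_{K'/\mathbb Q}$, then
$$L(\tfrac12,\pi\otimes\chi_D)\,L(\tfrac12,\pi\otimes\chi_D\chi_{K'})\ne0.$$

**(K)** (Kolyvagin–Logachev, Kato [Ka, Cor. 14.3].) If $f$ is a weight 2 newform with trivial character and $L(f\otimes\chi_D,1)\neq0$, then the $\chi_D$-part of $A_f(\mathbb Q(\sqrt D))$ is finite.

**(MW)** ([MW].) Two endomorphisms of a weakly complete lift of a smooth affine curve that have the same reduction act identically on its Monsky–Washnitzer cohomology.

**(I)** ([KRZ, §3].) On an open disc in a curve over $\mathbb C_2$, the abelian integral of a holomorphic differential is computed by termwise integration. Good reduction is not required.

Until the end of the proof of Theorem A, assume that $(E,p)$ is a counterexample to it. Thus $E$ has a Galois-stable Cartan structure $C_E$. Admissibility gives
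$$D\not\equiv2,5\pmod 8.\tag{1}$$

## 3. The 2-adic position of a counterexample

Let $\kappa$ be the quadratic character through which Galois acts on $C_E$, and let $K$ be its field. Complex conjugation has eigenvalues $1$ and $-1$ on $E[p]$, so it does not lie in $C_E^\times$. Hence $K$ is imaginary quadratic.

**Lemma 1.** *The field $K$ is $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-2})$, and $E$ has potentially good supersingular reduction at 2.*

*Proof.* The image of inertia at $p$ is cyclic, because $p\nmid|N(p)|$. If $\kappa$ were ramified at $p$, the projective image of this group would have order 2. But it has an element of order at least $(p-1)/4>2$ ([Se81, §8.4]; see also [MB, Thm. 3.1]).

Let $\ell\neq p$. If $E$ is potentially multiplicative at $\ell$, inertia acts by unipotent matrices up to sign. It therefore acts by $\pm1$, and $\kappa$ is unramified.

Now let $\ell$ be odd and of potentially good reduction. If $\ell\nmid D$, then $\mathbb Q_\ell^{\rm ur}(E[2])$ has degree 1 or 3 over $\mathbb Q_\ell^{\rm ur}$. Over this field $E$ is a quadratic twist of a Legendre curve with good reduction. So $\kappa$ is unramified.

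If $\ell\mid D$, then $\ell\equiv1\pmod4$ and the minimal discriminant has valuation 3 or 9. Over $\mathbb Q_\ell(\ell^{1/4})$ the curve has good ordinary reduction, with endomorphism ring $\mathbb Z[i]$. The image of inertia is generated by $i$, and a Frobenius acts as $u+vi$ with $u^2+v^2=\ell$ [ST]. Suppose $i\notin C_E^\times$. Its centraliser in the normaliser of $C_E^\times$ is then $\mathbb F_p^\times\cup\mathbb F_p^\times i$, so $p\mid uv$. This is impossible, since $0<|u|,|v|<\sqrt{|D|}<p$.

Thus $K$ is ramified exactly at 2. In particular, inertia at 2 does not act through $\pm1$. This excludes potentially multiplicative and potentially ordinary reduction. ∎

**Proposition 2.** *We have $p\equiv3\pmod4$ and $j(E)=\gamma_E^3$ with $\gamma_E\in12+32\mathbb Z_2$. The reduction of $E_{\overline{\mathbb Q}_2}$ can be identified with $\bar E$ so that $C_E$ becomes $s:=[\mathbf i]$.*

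*Proof.* Choose an identification and write $C_E=[v]$. By [ST], the Weil group of $\mathbb Q_2$ acts on all torsion of odd order through one homomorphism to $O[1/2]^\times$. Inertia maps into $O^\times$, and Frobenius maps to an element of norm 2.

Let $H\subset S_4$ be the image. Then $H\not\subset A_4$, and $hv=\kappa(h)v$ for $h\in H$. Since $\kappa$ is ramified, some $h\in V$ has $\kappa(h)=-1$. If $H$ also contained an element of order 3, it would contain $A_4$, which has no character of order 2. So $H$ is a 2-group. After changing the identification by an element of $O^\times$, it lies in the stabiliser $\Sigma$ of the $\mathbf i$-axis.

The dihedral group $\Sigma$ has three subgroups of index 2: the group $V$, the cyclic group $Z$ of rotations about $\mathbf i$, and a second four-group $V'$. Each defines a quadratic character of the Weil group, possibly trivial. The character for $V$ is that of the unramified extension $\mathbb Q_2(\sqrt{-3})$.

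To find the character for $V'$, write $E:y^2=x^3+a_4x+a_6$, with discriminant $\Delta$ and $a_6\neq0$. The group $S_4\cong\mathrm{PGL}_2(\mathbb F_3)$ permutes the roots $x_1,\dots,x_4$ of the 3-division polynomial
$$x^4+2a_4x^2+4a_6x-a_4^2/3.$$
Number them so that $V'=\langle(12),(34)\rangle$. Then $z=(x_1+x_2)^2$ lies in $\mathbb Q_2^\times$, and $V'$ corresponds to $\sqrt z$. The resolvent cubic reads $(3z+4a_4)^3=-\Delta$.

Put $\delta=-3z-4a_4$ and $\gamma_E=-48a_4/\delta$. Then
$$\delta^3=\Delta,\qquad \gamma_E^3=j(E),\qquad 36z=\delta(\gamma_E-12).$$
Write $\sim$ for equality modulo squares in $\mathbb Q_2^\times$. Since $\delta\sim D\sim\gamma_E^3-1728$, we get
$$z\sim Q:=\gamma_E^2+12\gamma_E+144 .$$
So $V'$ corresponds to $\sqrt Q$, and $Z$ corresponds to $\sqrt{-3Q}$.

Supersingularity gives $\gamma_E\in2\mathbb Z_2$. The possibilities are as follows; the last column is filled in only where we need it.

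| $\gamma_E$ | square class of $Q$ | $D \bmod 8$ |
|---|---|---|
| $2b$, $b\equiv1 \pmod 4$ | 3 | 2 |
| $2b$, $b\equiv3 \pmod 4$ | 7 | |
| $4b$, $b\equiv0 \pmod 8$ | 1 | 5 |
| $4b$, $b\equiv5 \pmod 8$ | 1 | 2 |
| $4b$, $b\equiv2 \pmod 8$ | 3 | 5 |
| $4b$, $b\equiv3 \pmod 8$ | 3 | |
| $4b$, $b\equiv1,4,6,7 \pmod 8$ | 5 or 7 | |

Suppose $v\notin\mathbb F_p\mathbf i$. Its projection to the $\mathbf{jk}$-plane is an eigenvector of $H$ with eigenvalues $\pm1$, so $H$ has no element of order 4. As $H\not\subset V$, this forces $H\subset V'$ and $Q\sim1$. The table then contradicts (1).

Hence $C_E=[\mathbf i]$. This is a field, so $p\equiv3\pmod4$. Moreover $K\otimes\mathbb Q_2=\mathbb Q_2(\sqrt{-3Q})$. Since $Q$ has even valuation, Lemma 1 gives $K=\mathbb Q(i)$ and $Q\sim3$. The table and (1) leave only $\gamma_E\equiv12\pmod{32}$. ∎

## 4. The fibre product near its supersingular points

An *orientation* of an elliptic curve in characteristic 0 is a cyclic ordering of its three points of order 2. On a Weierstrass model, it amounts to the square root
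$$w=4(x_1-x_2)(x_2-x_3)(x_3-x_1)$$
of the discriminant, where the $x_i$ are now the abscissae of those points.

Let $X/\mathbb Q$ be the smooth projective modular curve of oriented elliptic curves with a Cartan structure. It is the normalised fibre product of $X_{\rm ns}(2)$ and $X_{\rm ns}^+(p)$. Reversing the orientation gives an involution $\iota$.

Let $\Omega^-$ be the space of holomorphic differentials on $X_{W[1/2]}$ on which $\iota$ acts by $-1$. Isogenies of degree prime to $2p$ transport both structures. This gives Hecke operators $T_\ell$ on $\Omega^-$ for primes $\ell\nmid2p$.

### Local expansions

The universal deformation of $\bar E$ is
$$\mathcal E_a:\ y^2+axy+y=x^3\quad\text{over } R=W[[a]].$$
Its discriminant is $a^3-27$ and its Hasse invariant is $a \bmod 2$. Put $R'=R[w]/(w^2-a^3+27)$.

Each $C\in\mathcal S$ lifts uniquely to $\mathcal E_a$ and gives a map $\operatorname{Spec}R'[1/2]\to X$. The pullback of $\omega\in\Omega^-$ is
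$$\omega_C=G_C\,\frac{da}{2w},\qquad G_C\in R[1/2].$$
Let $L\subset\Omega^-$ be the $W$-lattice on which all the $G_C$ lie in $R$.

Let $\alpha\in O$ have norm prime to $2p$. Its kernel lifts to $\mathcal E_a$, and the quotient is again a deformation of $\bar E$. Universality gives a local $W$-endomorphism $g_\alpha$ of $R$.

Transporting the orientation extends it by $g_\alpha(w)=u_\alpha w$. Here $u_\alpha\in R[1/2]$ has unit square, so $u_\alpha\in R^\times$. By construction,
$$\omega_C=g_u^*\omega_{uCu^{-1}}\quad(u\in O^\times),\qquad (T_\ell\omega)_C=\sum_{\alpha\in O^\times\backslash O(\ell)}g_\alpha^*\omega_{\alpha C\alpha^{-1}},\tag{2}$$
where $O(\ell)$ is the set of elements of norm $\ell$. In particular $L$ is Hecke-stable.

The action on $\operatorname{Lie}\bar E$ is a surjection $O\to\mathbb F_4$. Let $\chi:O_2^\times\to\mu_3(W)$ be the inverse of its Teichmüller lift. Étale isogenies preserve the Hasse invariant, so
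$$g_\alpha(a)\equiv\chi(\alpha)a\pmod{(2,a^2)}.\tag{3}$$

**Lemma 3.** *Every $\eta=G\,da/2w$ with $G=\sum G_na^n\in R$ can be written uniquely as*
$$\eta=(c_0+c_1a)\frac{da}{2w}+d(hw),\qquad c_0,c_1\in W,\quad h\in R.$$
*The functional $c(\eta):=c_0$ satisfies $c(\eta)\equiv G_0+2G_3\pmod4$.*

*Proof.* The equation to solve is $G=c_0+c_1a+3a^2h+2(a^3-27)h'$. The map $(c_0,c_1,h)\mapsto G$ is bijective modulo 2. The modules involved are torsion-free and 2-adically complete, so the map is bijective. The coefficients of $1$ and $a^3$ give $G_0=c_0-54h_1$ and $G_3=5h_1-216h_4$. ∎

**Lemma 4.** *We have $c(g_\alpha^*\eta)=\chi(\alpha)\,c(\eta)$.*

*Proof.* Write $g=g_\alpha$ and $u=u_\alpha$. Choose $\varpi$ with $\varpi^3=2$, and $w_0=\sqrt{-27}\in W$.

*Step 1: $u(0)\equiv1\pmod4$.* For $a\in2W$, the points of order 2 on $\mathcal E_a$ have abscissae $x_i=\xi_i/\varpi^2$, where the $\xi_i$ are the roots of
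$$\xi^3+a^2\varpi^{-4}\xi^2+2a\varpi^{-2}\xi+1 .$$
Modulo $\varpi$, these are the three cube roots of unity. Expanding the definition of $w$ gives
$$w=3-\tfrac12a^3-2(\xi_1^2\xi_2+\xi_2^2\xi_3+\xi_3^2\xi_1)\equiv3-2\,x_2/x_1\pmod{2\varpi}.$$
So the residue of $x_2/x_1$ determines $w\in W$ modulo 4.

The points of order 2 lie in the formal group, where $x=z^{-2}(1+O(z))$. An isogeny of odd degree is an isomorphism of formal groups, so it preserves this residue. Apply this to $\mathcal E_0\to\mathcal E_{a'}$, where $a'\in 2W$ is the constant term of $g(a)$. We obtain $u(0)w_0\equiv w_0\pmod 4$.

*Step 2.* Substitute $a=-3\varpi^2\mu$ and $w=w_0(1+2\lambda)$. The equation of $R'$ becomes
$$\lambda^2+\lambda=\mu^3 .$$
Thus $R'$ embeds in the weak completion $A^\dagger$ of this smooth affine curve over $W[\varpi]$.

By (3), $g(\mu)$ lies in $A^\dagger$ and is congruent to $\chi(\alpha)\mu$ modulo $\varpi$. The element $g(\lambda)=u\lambda+(u-1)/2$ satisfies $g(\lambda)^2+g(\lambda)=g(\mu)^3$. It therefore lies in $A^\dagger$ and reduces to $\lambda$ or $\lambda+1$. Evaluating at $\mu=\lambda=0$ and using Step 1, we see that it reduces to $\lambda$.

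By (MW), $g$ acts on $H^1$ as the map $(\mu,\lambda)\mapsto(\chi(\alpha)\mu,\lambda)$ does. This $H^1$ has the standard basis $d\mu/(1+2\lambda)$, $\mu\,d\mu/(1+2\lambda)$. Up to constants, these are $da/2w$ and $a\,da/2w$, and $g$ multiplies them by $\chi(\alpha)$ and $\chi(\alpha)^2$. The class of $\eta$ has coordinates $(c_0,c_1)$ in the latter basis, which proves the lemma. ∎

### Quaternionic forms

Define
$$M=\{\phi:\mathcal S\to W\ \mid\ \phi(C)=\chi(u)\phi(uCu^{-1})\text{ for all }u\in O^\times\},$$
$$(T_\ell\phi)(C)=\sum_{\alpha\in O^\times\backslash O(\ell)}\chi(\alpha)\phi(\alpha C\alpha^{-1}).$$
By (2) and Lemma 4, the rule $c(\omega)(C)=c(\omega_C)$ defines a Hecke-equivariant map
$$c:L\longrightarrow M.$$

Fix $C_0\in\mathcal S$. To $\phi\in M$ attach the function
$$\Phi(bh)=\chi(h_2)\,\phi(h_pC_0h_p^{-1})\qquad(b\in B^\times,\ h\in\widehat O^\times).\tag{4}$$
This identifies $M_{\mathbb C}$, Hecke-equivariantly, with a space of automorphic forms on $B^\times$ with trivial central character. They transform by $\chi$ at 2, are fixed by the normaliser of $C_0$ at $p$, and are unramified elsewhere.

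Hence there is an orthogonal decomposition $M_{\mathbb C}=\bigoplus M[\pi']$. No $\pi'$ occurring is one-dimensional, because $\chi$ does not factor through the norm.

Likewise $\Omega^-_{\mathbb C}=\bigoplus\Omega^-[\pi]$. The local conditions here are the same at odd primes, with the sign character at 2. The representation $\pi_2'$ restricts to $\chi\oplus\chi^{-1}$ on $O_2^\times$, so (JL) gives
$$\dim\Omega^-[\pi]\ge\dim M[\pi'].\tag{5}$$

## 5. Lifting quaternionic forms to integral differentials

Let $\mathbb T$ be the finite $W$-algebra generated by the $T_\ell$ acting on $L\oplus M$. Let $I$ be the ideal generated by the $T_\ell$ with $\ell\equiv3\pmod4$ and $\ell\ne p$. Let $e\in\mathbb T$ be the idempotent of those local factors whose maximal ideal contains $I$. Then $1-e\in I$.

**Proposition 5.** *The map $c:eL\to eM$ is an isomorphism.*

*Proof.* By (5), $\operatorname{rank}eL\ge\operatorname{rank}eM$. So it suffices to prove injectivity modulo 2. A non-zero kernel would contain a non-zero element killed by a maximal ideal of $e\mathbb T$. There would then be $\omega\in L\setminus2L$ with
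$$c(\omega)\in2M,\qquad I\omega\subset2L.$$

Let $Y(p)/W$ be the smooth affine moduli scheme of full level $p$ structures. By Kodaira–Spencer, $2\omega$ is a weight 2 cusp form $f=h\sqrt\Delta$, where $h$ has weight $-4$ on $Y(p)[1/2]$.

The completed local rings of $Y(p)$ at supersingular points are copies of $R$, and every component of the special fibre contains such a point. Therefore $h$ is integral and non-zero modulo 2. So $f^2=h^2\Delta$ is an integral cusp form of weight 4 and level $p$, non-zero modulo 2. Its reduction has three properties.

* It vanishes to order at least 2 at every supersingular point. Indeed, Lemma 3 gives $G_C(0)\in2W$ for all $C$.
* At every cusp, its expansion involves only odd powers of $q^{1/p}$. This is because $f=h\sqrt\Delta$ involves only odd powers of $q^{1/2p}$.
* It is killed by $T_\ell$ for $\ell\equiv3\pmod4$, $\ell\neq p$. On an étale cover of $Y(p)$, each summand of $T_\ell f$ is an integral multiple of $\sqrt\Delta$. Hence $T_\ell(f^2)\equiv(T_\ell f)^2\equiv0\pmod2$.

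Divide this reduction by the square of the Hasse invariant. The result is a non-zero mod 2 cusp form of weight 2 and level $p$. It is killed by those $T_\ell$, and its $q$-expansions show that it is also killed by $T_2$.

Weight 2 cusp forms lift to characteristic 0. By the Deligne–Serre lifting lemma, there is a weight 2 newform of $p$-power level with $a_2\equiv0$ and $a_\ell\equiv0$ for those $\ell$, modulo a prime above 2. By Chebotarev, its residual representation has trace 0 on every Galois element that moves $i$.

The field $\mathbb Q(i)$ is wildly ramified at 2. So some element $\sigma$ of inertia moves $i$ and has $\psi(\sigma)\ne1$, with $\psi$ as in (F). Its trace is $\psi(\sigma)+\psi(\sigma)^2=1$, a contradiction. ∎

## 6. A Gross vector that is non-zero modulo 4

Call $\pi$ and the corresponding $\pi'$ *good* if $L(\frac12,\pi\otimes\chi_D)\ne0$. Call an element of $M$ or $\Omega^-$ good if it has components only in good representations. Hecke operators preserve goodness.

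**Proposition 6.** *There is a good $\phi\in eM$ with $\phi(s)\not\equiv0\pmod4$.*

*Proof.* **Step 1: Hecke operators at $s$.** The group $Q_8$ fixes $s$ and lies in $\ker\chi$. So the summand defining $(T_n\phi)(s)$ is constant on orbits for right multiplication by $V=Q_8/\{\pm1\}$. This action is the action of $V$ on the lines $\ker\alpha\subset\bar E[n]$.

For a prime $n\equiv3\pmod4$, $n\neq p$, the action is free. Hence $(IM)(s)\subset4W$, and
$$(e\phi)(s)\equiv\phi(s)\pmod4\qquad(\phi\in M).\tag{6}$$
It therefore suffices to find a good $\phi\in M$ with $\phi(s)\not\equiv0\pmod4$.

For a prime $n=u^2+v^2\equiv1\pmod4$, the non-free orbits are $\{u\pm v\mathbf i\}$, $\{u\pm v\mathbf j\}$ and $\{u\pm v\mathbf k\}$. The character $\chi$ is trivial on these elements. Writing $(u+vi)^2=b_1+b_2i$ and conjugating $\mathbf i$ by them, we find
$$((T_n-2)\phi)(s)\equiv2\bigl(\phi([b_1\mathbf i+b_2\mathbf j])+\phi([b_1\mathbf i+b_2\mathbf k])\bigr)\pmod4.\tag{7}$$

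**Step 2: Gross vectors.** Let $r\equiv1\pmod4$ be a prime not dividing $D$, such that $m=|D|r$ is a square modulo $p$. Let $\mathcal X$ be the set of $x=x_1\mathbf i+x_2\mathbf j+x_3\mathbf k\in O$ of norm $m$. Then $[x]\in\mathcal S$ for each $x\in\mathcal X$.

Since $m$ is a sum of two squares, we can choose $x_0\in\mathcal X$ in the $\mathbf{ij}$-plane. Put $K'=\mathbb Q(x_0)$ and $C_0=[x_0]$. The field $K'$ has discriminant $-4m$ and ring of integers $\mathbb Z[x_0]$.

The character $\chi_D\circ\mathrm N_{K'/\mathbb Q}$ is an unramified genus character. It belongs to the factorisation $-4m=D\cdot(-4r)$ if $D>0$, and $-4m=4D\cdot r$ if $D<0$. Also $\chi$ is trivial on the 2-adic units of $K'$, because 2 ramifies in $K'$.

Every $x\in\mathcal X$ equals $hx_0h^{-1}$ for some $h\in\widehat O^\times$. At odd primes this is the conjugacy of embeddings of a maximal order. At 2 it follows from $B_2^\times=O_2^\times K_2'^\times$. By the preceding paragraph,
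$$\epsilon(x)=\chi(h_2)\,\chi_D(\operatorname{Nrd}h)$$
does not depend on the choice of $h$.

We have $\epsilon(uxu^{-1})=\chi(u)\epsilon(x)$ for $u\in O^\times$. Also $\epsilon(-x)=\epsilon(x)$, because $-x_0=\mathbf kx_0\mathbf k^{-1}$. Thus
$$\phi_m(C)=\sum_{x\in\mathcal X/\pm1,\ [x]=C}\epsilon(x)^{-1}$$
defines an element of $M$.

Write also $x=bx_0b^{-1}$ with $b\in B^\times$. The standard map $x\mapsto b^{-1}h$ sends $\mathcal X$ onto the class group of $K'$. Its fibres are the $O^\times$-conjugacy classes, each of size 12. By (4), for every $\phi\in M_{\mathbb C}$,
$$\sum_C\phi(C)\overline{\phi_m(C)}=6\sum_{\tau\in\mathrm{Cl}(K')}\chi_D(\mathrm N\tau)\,\Phi(\tau).$$
The right side is a toric period. By (W), $\phi_m$ is orthogonal to every $M[\pi']$ that is not good. So $\phi_m$ is good.

**Step 3: reduction to Gaussian integers.** Since $m\equiv1,2\pmod4$, exactly one coordinate of $x\in\mathcal X$ differs in parity from the other two. Let $\nu(x)\in\{1,2,3\}$ be its position.

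The kernel of $\chi$ is the unit group of $\mathbb Z_2[\mathbf i,\mathbf j]$, a ring that is commutative modulo 2. Conjugation by this kernel therefore preserves $\nu$, while the units of order 3 in $O$ permute the positions cyclically. It follows that
$$\epsilon(x)^{-1}\equiv\zeta_{\nu(x)}\pmod2,$$
where $\zeta_1,\zeta_2,\zeta_3$ are the three elements of $\mathbb F_4^\times$ in some order.

Interchanging $x_2$ and $x_3$, and using $\zeta_2+\zeta_3=\zeta_1$, gives
$$\phi_m([b_1\mathbf i+b_2\mathbf j])+\phi_m([b_1\mathbf i+b_2\mathbf k])\equiv\zeta_1\cdot\#\{x\in\mathcal X/\pm1:\ [x]=[b_1\mathbf i+b_2\mathbf j],\ \nu(x)\ne1\}\pmod 2.\tag{8}$$
The involution $x_3\mapsto-x_3$ acts on the counted set. Its fixed points are the classes with $x_3=0$, since $m$ is not a square. For those classes, $\nu(x)\ne1$ means that $x_2$ is odd.

Let $\Lambda=(\mathbb Z[i]/p)^\times/\mathbb F_p^\times$, a cyclic group of order $p+1$. Its subgroup $\Lambda^2$ of squares consists of the classes whose norm is a square modulo $p$. For $k$ prime to $p$, put
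$$\Xi_k=\sum_{\substack{\pm(x_1+x_2i)\\ x_1^2+x_2^2=k,\ x_2\text{ odd}}}\langle x_1+x_2i\rangle\ \in\mathbb F_2[\Lambda].$$
The count in (8) is congruent modulo 2 to the coefficient of $\langle b_1+b_2i\rangle$ in $\Xi_m$.

By Dirichlet's theorem for $\mathbb Z[i]$, every class of $\Lambda$ contains infinitely many Gaussian primes that are $\equiv1\pmod2$ and have prime norm. The support of $\Xi_m$ lies in $\Lambda^2$. So if $\Xi_m\neq0$, we can choose a prime $n=u^2+v^2$ with $\langle u+vi\rangle^2$ in that support. By (7) and (8), the good form $(T_n-2)\phi_m$ is then non-zero modulo 4 at $s$.

**Step 4: choosing $r$ so that $\Xi_m\ne0$.** Write $r=\beta\bar\beta$ with $\beta\equiv1\pmod2$. Unique factorisation gives
$$\Xi_m=\Xi_{|D|}\bigl(\langle\beta\rangle+\langle\beta\rangle^{-1}\bigr).$$
If $D$ has $k$ prime factors, the sum defining $\Xi_{|D|}$ has $2^k$ terms. Their classes in $\Lambda$ are distinct. Indeed, two terms $z,z'$ in the same class have equal norm, so $z'\equiv\pm z\pmod p$. Since $|z'\mp z|\le2\sqrt{|D|}<p$, this forces $z'=\pm z$.

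As $r$ varies, $\langle\beta\rangle$ runs through a full coset of $\Lambda^2$. If every $\Xi_m$ vanished, the support of $\Xi_{|D|}$ would be stable under every $\langle\beta\rangle^2$, and hence under $\Lambda^4$. This would give
$$\frac{p+1}4=|\Lambda^4|\le2^k\le\sqrt{2|D|},$$
contrary to $p>6\sqrt{|D|}$. ∎

## 7. Proofs of the theorems

### Proof of Theorem A

Take $\phi$ as in Proposition 6. By Proposition 5, there is $\omega\in eL$ with $c(\omega)=\phi$. The map $c$ is injective and Hecke-equivariant on $eL$, so strong multiplicity one shows that $\omega$ is good.

Choose an orientation of $E$. Together with $C_E$, it gives a point $P\in X(\mathbb Q(\sqrt D))$. Galois acts on the divisor class $[P-\iota P]$ through $\chi_D$.

By Eichler–Shimura theory, the isotypic quotient of $\operatorname{Jac}X$ belonging to a newform $f$ is $\mathbb Q$-isogenous to a power of $A_f$. By (K), the class $[P-\iota P]$ is torsion in each such quotient attached to a good representation. Hence the 2-adic abelian integral vanishes:
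$$\int_{\iota P}^{P}\omega=0.\tag{9}$$

We now compute this integral locally. Let $c_6$ be the usual invariant of $\mathcal E_a$, and put
$$\delta=-3(1-a^3/27)^{1/3},\qquad\gamma=\frac{a(a^3-24)}{\delta},\qquad t=\frac{c_6}{w}=\frac{-a^6+36a^3-216}{w}.$$
Then $\gamma^3=j(\mathcal E_a)$ and $t^2=\gamma^3-1728$. Differentiation gives
$$\frac{d\gamma}{2t}=(1-a^3/27)^{-1/3}\,\frac{da}{2w}.\tag{10}$$

The group $V$ acts faithfully on $R$ through the maps $g_u$. It fixes $t$ and $j$. It also fixes $\gamma$, because $V$ has no cubic character. Modulo 2, $\gamma$ is $a^4$ times a unit, so $R$ is free of rank 4 over $W[[\gamma]]$. Thus $R^V=W[[\gamma]]$.

By (2), $\omega_s$ is $V$-invariant. Hence
$$\omega_s=F(\gamma)\frac{d\gamma}{2t},\qquad F\in W[[\gamma]].$$
Since $\gamma=8a+O(a^4)$, Lemma 3 and (10) give $\phi(s)=c(\omega_s)\equiv3F(0)\pmod4$. Therefore
$$F(0)\not\equiv0\pmod4.\tag{11}$$

The stabiliser of $s$ in $O^\times$ is exactly $Q_8$. So the quotient by $V$ of the generic fibre of $\operatorname{Spf}R'$ embeds in $X_{\mathbb C_2}$ as the open subset
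$$\{(\gamma,t):\ |\gamma|<1,\ t^2=\gamma^3-1728\}.$$
By Proposition 2 this set contains $P$, and $\gamma(P)=\zeta\gamma_E$ for some cube root of unity $\zeta$. Inside it, consider the disc
$$t=8y,\qquad\gamma=12\zeta(1+y^2/27)^{1/3},\qquad|y|<1 .$$
Since $\gamma_E\equiv12\pmod{32}$, the points $P$ and $\iota P$ lie in this disc, with parameters $y_0$ and $-y_0$. We have $y_0\ne0$ because $j(E)\ne1728$.

On the disc, $\gamma\in4W[[y^2]]$ and $d\gamma/2t=dt/3\gamma^2$. By (11), $F(\gamma)/F(0)$ is a unit of $W[[y^2]]$. Therefore
$$\omega=\theta\,(1+u_1y^2+u_2y^4+\cdots)\,dy,\qquad\theta\neq0,\quad u_n\in W.$$
By (I),
$$\int_{\iota P}^{P}\omega=2\theta y_0\Bigl(1+\frac{u_1}{3}y_0^2+\frac{u_2}{5}y_0^4+\cdots\Bigr).$$
All the denominators are odd and $|y_0|<1$, so the bracket is a unit. The integral is non-zero, contradicting (9). ∎

### Proof of Theorem B

For $p>37$, a non-surjective image is conjugate into $N(p)$. So Theorem A gives part 3, and in particular the bound 37 for $D\in\{1,-1,-2\}$.

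If $\rho_{E,2}$ is not surjective, then either $D=1$ or $E$ has a rational 2-isogeny. The second case is Lemos's theorem [Le]. This proves part 2.

For part 1, let $p\ge11$. Here $j(E)-1728$ is a square. Theorem A excludes $N(p)$. The classification of the other maximal images [Zy, BDMTV] leaves three cases.

* $E$ has an isogeny of degree 11, 17 or 37. The six non-CM $j$-invariants concerned are all negative, so $j-1728$ is not a square.
* $E$ has a 13-isogeny. This is excluded for square discriminant by [Mo, Thm. C].
* $p=13$ and the projective image is $S_4$. The three $j$-invariants concerned have denominators $3^{13}$, $3^{13}$ and $5^{13}61^{13}$, none of which is a square.

Finally, infinitely many non-CM $j$-invariants have square discriminant and a rational 7-isogeny [Mo]. So the bound in part 1 is sharp. ∎

## References

* **[BDMTV]** J. Balakrishnan, N. Dogra, J. S. Müller, J. Tuitman, J. Vonk, *Explicit Chabauty–Kim for the split Cartan modular curve of level 13*, Ann. of Math. 189 (2019); *Quadratic Chabauty for modular curves: algorithms and examples*, Compos. Math. 159 (2023).
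* **[BH]** C. Bushnell, G. Henniart, *The local Langlands conjecture for GL(2)*, Springer, 2006.
* **[BPR]** Yu. Bilu, P. Parent, M. Rebolledo, *Rational points on $X_0^+(p^r)$*, Ann. Inst. Fourier 63 (2013).
* **[DD]** T. Dokchitser, V. Dokchitser, *Surjectivity of mod $2^n$ representations of elliptic curves*, Math. Z. 272 (2012).
* **[DM]** H. Darmon, L. Merel, *Winding quotients and some variants of Fermat's Last Theorem*, J. reine angew. Math. 490 (1997).
* **[Ed]** B. Edixhoven, *The weight in Serre's conjectures on modular forms*, Invent. Math. 109 (1992).
* **[FL]** L. Furio, D. Lombardo, *Serre's uniformity question and proper subgroups of $C_{ns}^+(p)$*, arXiv:2305.17780.
* **[Ka]** K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).
* **[KRZ]** E. Katz, J. Rabinoff, D. Zureick-Brown, *Uniform bounds for the number of rational points on curves of small Mordell–Weil rank*, Duke Math. J. 165 (2016).
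* **[Le]** P. Lemos, *Serre's uniformity conjecture for elliptic curves with rational cyclic isogenies*, arXiv:1702.01985; *Some cases of Serre's uniformity problem*, arXiv:1808.03110.
* **[Ma]** B. Mazur, *Rational isogenies of prime degree*, Invent. Math. 44 (1978).
* **[MB]** J. Moon-Black, *Congruence families of $X_{\rm ns}^+(\ell)$*, arXiv:2612.00111.
* **[Mo]** J. S. Morrow, *Composite images of Galois for elliptic curves over $\mathbf Q$ and entanglement fields*, arXiv:1707.04646.
* **[MW]** P. Monsky, G. Washnitzer, *Formal cohomology I*, Ann. of Math. 88 (1968).
* **[Pa]** P. Parent, *Towards the triviality of $X_0^+(p^r)(\mathbb Q)$ for $r>1$*, Compos. Math. 141 (2005).
* **[Se72]** J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
* **[Se81]** J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).
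* **[Se96]** J.-P. Serre, *Two letters on quaternions and modular forms (mod $p$)*, Israel J. Math. 95 (1996).
* **[ST]** J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).
* **[Tu]** G. C. Turcas, *On Serre's uniformity question and the Bombieri–Lang conjecture*, arXiv:2612.13015.
* **[Wa]** J.-L. Waldspurger, *Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de symétrie*, Compos. Math. 54 (1985).
* **[Ya]** J. W. Yap, *A new proof of Merel's uniform boundedness theorem*, arXiv:2611.39721.
* **[Zy]** D. Zywina, *On the possible images of the mod $\ell$ representations associated to elliptic curves over $\mathbb Q$*, arXiv:1508.07660.
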